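\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Efficient Estimation of Spectral Functionals\\ under High-Dimensional Elliptical Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately a functional $\tr\{f(T)B\}$ of a covariance or shape matrix can be estimated when the dimension is proportional to the sample size. Estimators from random matrix theory have variances above the Cram\'er--Rao bound in this regime. We prove that an excess is unavoidable and compute it exactly, for analytic $f$ and weighting matrices $B$ of any rank. As an operator-norm neighborhood of the parameter grows, the local minimax risk runs through the partial sums of an explicit series whose first term is the Cram\'er--Rao bound. Under a separation condition, the full sum is attained by a \textbf{D}ebiased \textbf{S}patial-sign \textbf{S}pectral (DSS) estimator. This estimator uses no estimates of individual eigenvalues and no moments of the radial variable, and it remains efficient for shape functionals when the data are known to be Gaussian. As applications, we obtain the efficiency bound for principal components in closed form and show that the separation condition for eigenprojections cannot be removed.
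\end{abstract}

\section{\textbf{Introduction}}

Many quantities reported in array processing and principal component analysis are scalar summaries of one large matrix. Examples are the energy of a steering vector in the signal subspace, the total power in a group of eigenvalues, and the log-determinant. Each is a \textbf{generalized spectral functional}
\begin{equation}\label{eq:psi}
\psi(T)=\tr\{f(T)B_n\},
\end{equation}
with a known function $f$ and a known symmetric matrix $B_n$. Since such data often have heavy tails, we allow elliptical observations
\begin{equation}\label{eq:ell}
x_i=\zeta_iT^{1/2}u_i,\qquad i=1,\dots,n.
\end{equation}
Here the $u_i$ are uniform on the unit sphere of $\mathbb R^p$, the $\zeta_i>0$ have a common unknown law, and all these variables are independent. We ask for the smallest asymptotic variance with which \eqref{eq:psi} can be estimated when $p/n\to c\in(0,\infty)$.

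For Gaussian data of lower dimension the answer is the Cram\'er--Rao bound. \citet{kol} proves this for sufficiently smooth $f$ and $B_n$ of bounded trace norm when $p\le n^a$ with $a<1$. \citet{kln} prove it for linear forms of eigenvectors when the effective rank is $o(n)$. For $c>0$, random matrix theory provides consistent estimators \citep{mestre} and central limit theorems \citep{bs,yao,hu}, but the variances are larger.

These results do not say whether the larger variance is forced by the problem or is a defect of the estimators. For the log-determinant, \citet{clz} obtain the asymptotic upper bound $-2\log(1-c)$ and the lower bound $2c$. For eigenvectors, \citet{lcpc} find minimax rates up to logarithmic factors. Invariance gives exact bounds in some problems with many nuisance parameters \citep{cj}, but a general $B_n$ leaves too few symmetries for that argument. To our knowledge, no efficiency bound for the class \eqref{eq:psi} has been available for $c>0$, even with Gaussian data. \citet[Section 4.4]{maleki} list the related theory of functional estimation in proportional-dimensional regression among current open problems.

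Our starting point is the approach of \citet{wyh} to testing a spiked eigenspace. They remove the radial variable by passing to
\[
y_i=\sqrt p\,x_i/\|x_i\|,\qquad C_n=n^{-1}\sum_{i=1}^ny_iy_i',
\]
and they work with weighted statistics $\tr\{f(C_n)B_n\}$ instead of estimated eigenvalues. Their direction test debiases a quadratic statistic by deleting the terms with a repeated observation. We apply this device at every degree and show that the resulting estimator is optimal, constant included.

The main difficulty is the lower bound. A smooth submodel of fixed dimension yields only the Cram\'er--Rao term. We instead perturb $T$ by a long sequence of weak random spikes. Each step moves $\psi$ by a small amount at the least possible cost in information. Many steps fit inside a small operator-norm ball, because their directions are nearly orthogonal. Our contributions are the following.
\begin{enumerate}
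\item We find the local asymptotic minimax risk of \eqref{eq:psi}, and the radii at which it jumps, for weighting matrices of any rank.
\item We construct an estimator that attains the bound over slowly shrinking neighborhoods without knowing their center. For shape functionals, robustness to the radial law costs nothing asymptotically.
\item We give the efficiency bound for the overlap between a fixed vector and a principal component. We also show that the separation condition of \citet{mestre} marks the exact boundary of estimation with mean squared error $O(1/n)$.
\end{enumerate}

Section~\ref{sec:bound} states the information bound. Section~\ref{sec:dss} constructs the estimator, and Section~\ref{sec:eig} treats eigenspaces. All proofs are in the Supplementary Material that follows.

\section{\textbf{Information bound for spectral functionals}}\label{sec:bound}

\subsection{Some preliminary definitions}

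We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. Two models are treated together, distinguished by an indicator $\iota$.
\begin{description}
\item[Model N ($\iota=0$).] The $x_i$ are independent $\mathcal N(0,T)$ vectors, and $y_i=x_i$.
\item[Model E ($\iota=1$).] The $x_i$ follow \eqref{eq:ell} with $\tr T=p$ and an arbitrary radial law, and $y_i=\sqrt p\,x_i/\|x_i\|$.
\end{description}
Let $T_n$ be the center of the neighborhood under study, and let $\Gamma$ be a contour around its spectrum. Normalize $\|B_n\|=1$ and put $k_n=\|B_n\|_1\in[1,p]$, which is the rank when $B_n$ is a projection. With $R(z)=(zI-T_n)^{-1}$, define
\begin{equation}\label{eq:AM}
A(z)=T_n^{1/2}R(z)T_n^{1/2},\qquad M(z)=T_n^{1/2}R(z)B_nR(z)T_n^{1/2},
\end{equation}
and three functions of $(z,w)$,
\[
\alpha=\frac{\tr\{M(z)M(w)\}}{k_n},\quad
\beta=\frac{\tr\{M(z)A(w)\}\tr\{A(z)M(w)\}}{nk_n},\quad
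\gamma=\frac{\tr\{A(z)A(w)\}}{n}.
\]
Let $D=(2\pi\ii)^{-1}\oint_\Gamma f(z)M(z)\,dz$ and $D_\iota=D-\iota p^{-1}\tr(D)\,T_n$. The bound is built from the terms
\begin{align}
v_{n,1}&=2\|D_\iota\|_F^2/k_n,\notag\\
v_{n,j}&=-\frac1{2\pi^2}\oint_\Gamma\oint_\Gamma f(z)f(w)
\bigl\{\alpha\gamma^{j-1}+(j-1)\beta\gamma^{j-2}\bigr\}\,dz\,dw,\qquad j\ge2,\label{eq:v}
\end{align}
and we set $V_{n,K}=\sum_{j=1}^Kv_{n,j}$. For Gaussian data, $k_nv_{n,1}/n$ is the Cram\'er--Rao bound.

For a radius $\delta$ and a truncation level $L\in(0,\infty]$, the normalized local minimax risk is
\[
\mathcal R_n(\delta,L)=\inf_{\widetilde\psi}\ \sup_{\|T-T_n\|\le\delta}
\E\min\Bigl\{\frac n{k_n}\bigl(\widetilde\psi-\psi(T)\bigr)^2,\ L\Bigr\}.
\]
The infimum is over all estimators. In Model E, every such supremum is restricted to $\tr T=p$ and also runs over all radial laws.

\subsection{Main theoretical results}

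\begin{assumption}\label{a1}
The ratio $c_n=p/n$ converges to $c\in(0,\infty)$.
\end{assumption}
\begin{assumption}\label{a2}
The matrices $T_n$ and $B_n$ are deterministic, real and symmetric, with $\|B_n\|=1$. The eigenvalues of $T_n$ lie in a fixed compact set $\mathcal S\subset(0,\infty)$. In Model E, $\tr T_n=p$.
\end{assumption}
\begin{assumption}\label{a3}
The set $\Omega\subset\mathbb C$ is a finite union of disjoint closed Jordan domains, each symmetric about the real axis, and contains $\mathcal S$ in its interior. Its boundary $\Gamma$ is piecewise smooth and positively oriented. The function $f$ is holomorphic near $\Omega$ and satisfies $f(\bar z)=\overline{f(z)}$.
\end{assumption}

No spiked structure is assumed. All radii below are at most $\delta_0=\frac12\operatorname{dist}(\mathcal S,\Gamma\cup\{0\})$, so that $\psi$ is defined on the whole neighborhood.

\begin{theorem}[Lower bound]\label{th:lower}
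Let Assumptions \ref{a1}--\ref{a3} hold and fix $K\ge1$. If
\[
\delta_n^K\sqrt{nk_n}\to\infty\qquad\text{and}\qquad\delta_n^{4K}L_n\to\infty,
\]
where $L_n=\infty$ is allowed, then in both models
\[
\mathcal R_n(\delta_n,L_n)\ge V_{n,K}-o(1).
\]
In Model E this remains true when the data are known to be Gaussian with unknown scale.
\end{theorem}

\begin{theorem}[Exact risk]\label{th:stair}
Let Assumptions \ref{a1}--\ref{a3} hold and fix $K\ge1$. If $\delta_n^K\sqrt{nk_n}\to\infty$ and $\delta_n^{K+1}\sqrt{nk_n}\to0$, then in both models
\[
\mathcal R_n(\delta_n,\infty)=V_{n,K}+o(1).
\]
\end{theorem}

Thus the $j$th term enters the risk when the radius passes $(nk_n)^{-1/(2j)}$. The Cram\'er--Rao bound describes a statistician who already knows $T$ up to $o\{(nk_n)^{-1/4}\}$ in operator norm.

\begin{remark}\label{rem:trunc}
For a fixed radius, Theorem~\ref{th:lower} holds for every $K$, however slowly $L_n$ diverges. It therefore also bounds from below the worst-case limiting variance of any estimator that is asymptotically centered normal uniformly over the neighborhood. Convergence of moments is not needed.
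\end{remark}

\begin{remark}
The sums $V_{n,K}$ play the role of the bounds of \citet{bhat} for unbiased estimators. One step of our proof is the variance inequality of \citet{bar} and \citet{kiefer}. Summing steps to dispose of the bias is a discrete form of the argument of \citet{hl}; see also \citet{dsh}. Priors with matching moments are used as in \citet{lns}, and weak random spikes are the contiguous alternatives of \citet{omh}. The new part is the construction of spikes that make all $K$ orders sharp together, in steps that can be repeated many times within a small ball.
\end{remark}

\section{\textbf{Debiased spatial-sign spectral estimator}}\label{sec:dss}

The estimator behind Theorem~\ref{th:stair} uses the center $T_n$. We now construct one that depends only on the data, $f$, $B_n$ and $\Omega$.

\subsection{Methodology}

Let $\Sigma=\E(y_1y_1')$ and $(n)_l=n(n-1)\cdots(n-l+1)$. Put $G_{n,0}=\tr B_n$ and
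\[
G_{n,l}=\frac1{(n)_l}\sum_{i_1,\dots,i_l\ \text{distinct}}
\tr\bigl(y_{i_1}y_{i_1}'\cdots y_{i_l}y_{i_l}'B_n\bigr).
\]
This statistic is unbiased for $\tr(\Sigma^lB_n)$. In Model E,
\[
G_{n,2}=\frac n{n-1}\tr\{(C_n^2-c_nC_n)B_n\},
\]
which contains the correction used by \citet{wyh}. Sums of this type at higher degree appear in \citet{kv} and in the higher-order influence functions of \citet{robins}.

The complement of $\Omega$ is connected. By the Bernstein--Walsh theorem \citep[Theorem 6.3.1]{ransford}, any $g$ holomorphic near $\Omega$ is within $C\rho^m$ on $\Omega$ of a polynomial of degree $m$, for some $\rho<1$. If $g(\bar z)=\overline{g(z)}$, we may therefore fix a real polynomial $g_n(z)=\sum_lg_{n,l}z^l$ of degree $O(\log n)$ with $\sup_\Omega|g-g_n|\le n^{-2}$. Set $G_n(g)=\sum_lg_{n,l}G_{n,l}$. The DSS estimator is
\begin{equation}\label{eq:dss}
\widehat\psi_n=G_n(f)+\frac{2\iota}p\bigl\{G_n(z^2f')-\widehat m\,G_n(zf')\bigr\},
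\quad
\widehat m=\min\Bigl\{\sqrt p,\ \frac{\sum_{i\ne j}(y_i'y_j)^2}{pn(n-1)}\Bigr\}.
\end{equation}
The second term accounts for the difference between $\Sigma$ and $T$ in Model E. In Model N it is absent, and the formula uses the raw observations.

\begin{assumption}[Separation]\label{a4}
The eigenvalues $\lambda_1,\dots,\lambda_p$ of $T_n$ satisfy
\[
\limsup_{n\to\infty}\ \max_{z\in\Gamma}\ \frac1n\sum_{a=1}^p\frac{\lambda_a^2}{|z-\lambda_a|^2}<1.
\]
\end{assumption}

For entire $f$ this holds with a large disk as $\Omega$. For $\log z$ and powers of $z$ it holds when $c<1$, with a large rectangle whose left side lies just to the right of the imaginary axis. Under Assumption~\ref{a4}, the Cauchy--Schwarz inequality keeps $|\gamma|$ below a constant less than one on $\Gamma\times\Gamma$. The series then converges geometrically, uniformly in large $n$, to
\begin{equation}\label{eq:V}
V_n=v_{n,1}-\frac1{2\pi^2}\oint_\Gamma\oint_\Gamma f(z)f(w)
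\Bigl\{\frac{\alpha\gamma}{1-\gamma}+\frac{\beta}{(1-\gamma)^2}\Bigr\}\,dz\,dw.
\end{equation}

\begin{theorem}[Efficiency]\label{th:eff}
Let Assumptions \ref{a1}--\ref{a4} hold. In both models, for every $\delta_n\to0$,
\[
\sup_{\|T-T_n\|\le\delta_n}\frac n{k_n}\E\bigl\{\widehat\psi_n-\psi(T)\bigr\}^2\le V_n+o(1).
\]
If moreover $\log(1/\delta_n)=o(\log n)$, then $\mathcal R_n(\delta_n,\infty)=V_n+o(1)$.
\end{theorem}

In Model E the law of $\widehat\psi_n$ does not depend on the radial variable, while the lower bound uses Gaussian data only. Discarding the norms therefore loses no information about these shape functionals at the Gaussian law, asymptotically. Our concern here is statistical accuracy. For nonpolynomial $f$, direct evaluation of \eqref{eq:dss} takes $n^{O(\log n)}$ operations.

\subsection{Linear spectral functionals}

Take Model N and $B_n=I$. Then $M=-dA/dz$, and the unnormalized bound becomes
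\[
\frac pnV_n=\frac1{2\pi^2}\oint_\Gamma\oint_\Gamma f'(z)f'(w)\log\{1-\gamma(z,w)\}\,dz\,dw.
\]
The Mar\v{c}enko--Pastur change of variable $x(z)=z+n^{-1}\sum_a\lambda_az/(z-\lambda_a)$ satisfies
\[
1-\gamma(z,w)=\frac{x(z)-x(w)}{z-w}.
\]
Hence $-2\,\partial_z\partial_w\log(1-\gamma)$ is the covariance kernel of \citet{bs}, written in the variable $z=-1/\underline m(x)$, where $\underline m$ is the companion Stieltjes transform. Theorem~\ref{th:eff} identifies this kernel as an information bound. For $f=\log$ and $c<1$ we get $(p/n)v_{n,j}=2c_n^j/j$. The local minimax risk is then $-2\log(1-c)$, so the upper bound of \citet{clz} is the sharp one.

\section{\textbf{Eigenspace functionals}}\label{sec:eig}

In this section $B_n=\theta\theta'$ for a deterministic unit vector $\theta$, so $k_n=1$. The target is $\theta'\Pi\theta$, where $\Pi$ projects onto the eigenvectors of $T$ with eigenvalues above a point $x_*\notin\mathcal S$. We take for $\Omega$ two large rectangles, one on each side of the line $\operatorname{Re}z=x_*$ and close to it. We set $f=1$ on the right rectangle and $f=0$ on the left. Since $\tr D=\tr\{T_nf'(T_n)B_n\}=0$, the two models have the same bound. Assumptions \ref{a1} and \ref{a2} remain in force.

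\subsection{Principal components}

\begin{proposition}\label{pr:pc}
Let $T_n=(I+d\,ee')/(1+\iota d/p)$ with fixed $d>0$ and $\|e\|=1$, and suppose that $(\theta'e)^2\to t\in(0,1]$. Let $\psi(T)$ be the squared inner product of $\theta$ with the leading unit eigenvector of $T$.

(i) If $d>\sqrt c$, $\delta_n\to0$ and $\log(1/\delta_n)=o(\log n)$, then
\[
\mathcal R_n(\delta_n,\infty)\longrightarrow
\frac{4(1+d)\,t(1-t)}{d^2-c}+\frac{2c\,(1+d)^2(d^2+c)\,t^2}{(d^2-c)^3}.
\]

(ii) If $d\le\sqrt c$, then $\mathcal R_n(\delta,L_n)\to\infty$ for every fixed $\delta\in(0,\delta_0]$ and every $L_n\to\infty$.
\end{proposition}

At $c=0$ the limit in (i) reduces to the bound of \citet{kln}, transformed to the squared overlap. For $c>0$ that term is inflated, and a second term appears which is positive even when $\theta=e$.

\begin{remark}
The neighborhoods here contain matrices whose background is only approximately spherical. If $T=I+d\,ee'$ is known to hold exactly, then
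\[
(\theta'e)^2=\frac{\{\theta'(T-I)\theta\}^2}{\theta'(T-I)^2\theta},
\]
and two moments suffice for every $d>0$. Part (ii) shows that the exactly spherical background used by \citet{wyh} carries essential information about weak spikes.
\end{remark}

\subsection{Necessity of separation}

Suppose that the spectral distribution $F_n$ of $T_n$ converges weakly to $F$, and put
\[
\Xi(x)=c\int\frac{\lambda^2}{(x-\lambda)^2}\,dF(\lambda).
\]
When $F$ has finitely many atoms, $\Xi$ has a unique minimum between any two adjacent ones. The estimators of \citet{mestre} require this minimum to be less than one.

\begin{proposition}\label{pr:sep}
Suppose that $x_*\notin\mathcal S$ and $\Xi'(x_*)=0$.

(i) If $\Xi(x_*)<1$, then Theorem~\ref{th:eff} applies to $\theta'\Pi\theta$, and $V_n=O(1)$.

(ii) If $\Xi(x_*)\ge1$, then $\mathcal R_n(\delta,L_n)\to\infty$ for every sequence of unit vectors $\theta$, every fixed $\delta\in(0,\delta_0]$ and every $L_n\to\infty$.
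\end{proposition}

In case (ii), which includes the critical value, no estimator has mean squared error $O(1/n)$ throughout a neighborhood. By Remark~\ref{rem:trunc}, uniform root-$n$ asymptotic normality with bounded variance is impossible as well.

\section*{\textbf{Supplementary Material}}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{S.\arabic{subsection}}

We write $k=k_n$ and take $n$ large. Constants $C$ do not depend on $n$, on the parameter within the neighborhood, or on the estimator. Let $\mathbb S$ be the space of real symmetric $p\times p$ matrices, with $\langle X,Y\rangle=\tr(XY)$. On $\Gamma$ we have $\|A(z)\|+\|M(z)\|\le C$ and $\|M(z)\|_1\le Ck$.

\subsection{Trace forms}

For small $X$, Cauchy's formula and the resolvent series give
\[
\psi\{T_n^{1/2}(I+X)T_n^{1/2}\}=\psi(T_n)+\sum_{j\ge1}\tau_j(X,\dots,X),
\]
where
\begin{equation}\label{eq:tau}
\tau_j(X_1,\dots,X_j)=\frac1{2\pi\ii}\oint_\Gamma f(z)\tr\{M(z)X_1A(z)X_2\cdots A(z)X_j\}\,dz.
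\end{equation}
Each $\tau_j$ is real on $\mathbb S^j$. We call $h(X_1,\dots,X_j)=\tr(A_1X_1\cdots A_jX_j)$, with complex matrices $A_l$, a \emph{trace form}.

Let $h$ be any $j$-linear form and $h^s$ its average over permutations of the arguments. For a centered random $Z\in\mathbb S$ with independent copies $Z_l$, define
\[
[h]_Z^2=\frac{j!}{kn^{j-1}}\E|h^s(Z_1,\dots,Z_j)|^2
=\frac1{kn^{j-1}}\sum_{\pi}\E\,h(Z_1,\dots,Z_j)\overline{h(Z_{\pi1},\dots,Z_{\pi j})}.
\]
This is a seminorm in $h$. Its square is a multiple of the quadratic form of $\operatorname{Cov}(Z)^{\otimes j}$ at $h^s$, so it increases with $\operatorname{Cov}(Z)$ in the positive semidefinite order. Let $W\in\mathbb S$ be centered Gaussian with $\E W_{ab}W_{cd}=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$, so that $\Var\langle X,W\rangle=2\|X\|_F^2$.

\begin{lemma}\label{l:wick}
Suppose that a trace form satisfies $\|A_l\|\le\kappa\omega_l$ and $\|A_l\|_F\le\sqrt n\,\omega_l$ for all $l$, and $\|A_1\|_1\le\kappa k\omega_1$. Then
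\[
[h]_W^2\le2j\kappa^2(1+2j\kappa^2/n)^j\prod_l\omega_l^2.
\]
Moreover, $[\tau_j]_W^2=v_{n,j}+O(1/n)$ for each fixed $j\ge2$.
\end{lemma}

\begin{proof}
By scaling, take all $\omega_l=1$. Each of the two traces has $2j$ summation indices. These are paired once by the $W$'s and once by the $A$'s. Taking expectations and summing over $\pi$ gives one term for each bijection between the two index sets that maps $W$-pairs to $W$-pairs.

Such a bijection places two perfect matchings on the first index set: its own $A$-pairs $\mathfrak a$, and the image $\mathfrak b$ of the $A$-pairs of the second trace. The term is a product of traces, one for each cycle of $\mathfrak a\cup\mathfrak b$. A cycle with $2s$ matrices, possibly transposed or conjugated, contributes at most $n\kappa^{2s-2}$ in modulus. The cycle through $A_1$ contributes at most $k\kappa^{2s}$. A term with $\ell$ cycles is thus at most $\kappa^2(k/n)n^\ell\kappa^{2(j-\ell)}$.

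The $W$-pairs and $A$-pairs of a trace form a single cycle. Hence $\mathfrak b$ and the image of one index determine the bijection, and each $\mathfrak b$ arises at most $2j$ times. We also have
\[
\sum_{\mathfrak b}x^{\ell(\mathfrak b)}=x(x+2)\cdots(x+2j-2),
\]
the sum being over all perfect matchings. Indeed, the partner of a given index either closes a cycle or joins two pairs of $\mathfrak a$ in one of $2j-2$ ways, and induction applies. With $x=n/\kappa^2$ this gives the first claim.

For the second claim, use the same expansion with the matrices at $z$ in one trace and at $w$ in the other. Terms with fewer than $j$ cycles total $O(kn^{j-2})$. There are $j$ cycles exactly when $\mathfrak b=\mathfrak a$, which occurs for the $2j$ rotations and reflections. Two of these pair $M(z)$ with $M(w)$, and each gives $kn^{j-1}\alpha\gamma^{j-1}$. Each of the other $2(j-1)$ gives $kn^{j-1}\beta\gamma^{j-2}$. Integration yields \eqref{eq:v}.
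\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}

\paragraph{A Gaussian submodel.}
For small $H\in\mathbb S$ put
\[
T_H=T_n^{1/2}(I+H)T_n^{1/2},\quad s_H=\frac{\iota\tr(T_nH)}p,\quad
\phi(H)=\sqrt{\frac nk}\Bigl\{\psi\Bigl(\frac{T_H}{1+s_H}\Bigr)-\psi(T_n)\Bigr\}.
\]
Let $P_H$ be the law of $n$ independent $\mathcal N(0,T_H)$ vectors. It belongs to the model, with parameter $T=T_H/(1+s_H)$ and $\|T-T_n\|\le C\|H\|$. Cauchy's formula extends $\phi$ holomorphically to small complex symmetric $H$.

Set $\tau_1^*=\langle D_\iota,\cdot\rangle$ and $\tau_j^*=\tau_j$ for $j\ge2$. Let $\mathfrak t_j\in\mathbb S^{\otimes j}$ be the tensor that represents the symmetrization of $\tau_j^*$. By the definition of $v_{n,1}$ and Lemma~\ref{l:wick},
\begin{equation}\label{eq:norm}
\frac nk\,j!\Bigl(\frac2n\Bigr)^j\|\mathfrak t_j\|^2=[\tau_j^*]_W^2=v_{n,j}+O(1/n),
\end{equation}
where the norm of a tensor is Euclidean.

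\paragraph{Random spikes.}
Fix $j\le K$, and put $r_1=k$ and $r_2=\dots=r_j=n$. There are random $A_1,\dots,A_j\in\mathbb S$ such that
\[
\|A_l\|\le C,\qquad\|A_l\|_1\le Cr_l,\qquad\tau_j^*(X,\dots,X)=\E\tr(A_1X\cdots A_jX).
\]
For $j=1$ take $A_1=D_\iota$. For $j\ge2$, split each matrix in \eqref{eq:tau} into real and imaginary parts. Draw $z\in\Gamma$ and one of the $2^j$ resulting terms uniformly, and absorb the real part of the scalar weight into $A_1$.

Given these matrices, write $A_l=\sum_q\sigma_qe_qe_q'$ in an orthonormal eigenbasis. With independent uniform signs $\varepsilon_q$, drawn afresh for each $l$, define
\[
a_l=(nr_l)^{-1/4}\sum_q\varepsilon_q|\sigma_q|^{1/2}e_q,\qquad
b_l=(nr_l)^{-1/4}\sum_q\varepsilon_q\operatorname{sgn}(\sigma_q)|\sigma_q|^{1/2}e_q.
\]
Conditionally on the matrices, $\E b_la_l'=A_l/\sqrt{nr_l}$, and each $w\in\{a_l,b_l\}$ satisfies
\begin{equation}\label{eq:subg}
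\|w\|^2\le C\sqrt{r_l/n},\qquad
\E e^{x'w}\le\exp\bigl(C\|x\|^2/\sqrt{nr_l}\bigr)\quad(x\in\mathbb R^p).
\end{equation}
With further independent signs $\xi_1,\dots,\xi_j$ and $b_{j+1}=b_1$, let
\[
\Delta=\sum_{l=1}^j\xi_l\,(a_lb_{l+1}'+b_{l+1}a_l')=UJU'.
\]
Here $U$ has the $2j$ columns $a_l,b_l$, and $J$ is symmetric with $\|J\|=1$. In particular $\|U\|\le C$ and $\|\Delta\|_1\le C$.

Let $\nu_j^\pm$ be the law of this construction given $\xi_1\cdots\xi_j=\pm1$, and let $\mu_j=(\nu_j^+-\nu_j^-)/2$. Integration against $\mu_j$ is expectation with weight $\xi_1\cdots\xi_j$. It annihilates every polynomial in $\Delta$ of degree less than $j$. At degree $j$,
\[
\int\langle\Delta,X\rangle^jd\mu_j=j!\,2^j\,\E\prod_la_l'Xb_{l+1}
=j!\Bigl(\frac2n\Bigr)^j\sqrt{\frac nk}\ \tau_j^*(X,\dots,X).
\]
By polarization,
\begin{equation}\label{eq:mom}
\int\Delta^{\otimes j}d\mu_j=j!\Bigl(\frac2n\Bigr)^j\sqrt{\frac nk}\ \mathfrak t_j.
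\end{equation}

\begin{lemma}\label{l:step}
Let $\epsilon>0$ and $\|H\|$ be below a sufficiently small constant, and put $S=(I+H)^{-1}$ and $\eta=\epsilon+\|H\|+1/n$. For $i\le j\le K$,
\begin{gather}
\int|\phi(H+\epsilon\Delta)-\phi(H)|^2d\nu_j^\pm\le C,\label{eq:sa}\\
\int\phi(H+\epsilon\Delta)\,d\mu_j=\epsilon^j\{v_{n,j}+O(\eta)\},\label{eq:sb}\\
\iint\det(I-\epsilon^2S\Delta S\widetilde\Delta)^{-n/2}\,d\mu_i(\Delta)\,d\mu_j(\widetilde\Delta)
=\epsilon^{i+j}\{\mathbf 1_{i=j}v_{n,j}+O(\eta)\}.\label{eq:sc}
\end{gather}
\end{lemma}

\begin{proof}
We allow complex $t$ and complex symmetric $H$ with $|t|,\|H\|\le t_0$, where $t_0$ is a small constant. We use the following fact twice. If $\Phi(t,H)$ is holomorphic, bounded by $C$ and divisible by $t^j$, then $\Phi/t^j$ is bounded by the maximum principle. By the Schwarz lemma on complex lines, $\Phi/t^j$ then differs from its value at the origin by $O(|t|+\|H\|)$.

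\emph{The functional.} For complex $|s|\le3t_0$ let $\Psi(t,s)=\sqrt{n/k}\,\psi\{T_{H+t\Delta}/(1+s)\}$. Put $\widetilde R=\{zI-T_H/(1+s)\}^{-1}$ and $V=\widetilde RT_n^{1/2}U$. By the resolvent series, adding $t\Delta$ to $H$ changes $\widetilde R$ by $VQV'$ with $\|Q\|\le C$. Hence
\[
|\Psi(t,s)-\Psi(0,s)|\le C\sqrt{n/k}\oint_\Gamma\bigl\||B_n|^{1/2}V\bigr\|_F^2\,|dz|.
\]
Let $w$ be a column of $U$ and $X$ a deterministic complex matrix. By \eqref{eq:subg} and Minkowski's inequality over the rows of $X$, the $L^2$ norm of $\|Xw\|^2$ is at most $C\|X\|_F^2/\sqrt{nk}$. Here $\|X\|_F^2\le Ck$, so $\Psi(t,s)-\Psi(0,s)$ has $L^2$ norm at most $C$. By Cauchy's formula on $|s|=3t_0$, the same holds for the suprema over $|s|\le2t_0$ of this difference and of its $s$-derivative.

Next, $|\Psi(0,s)|\le C\sqrt{nk}\le Cn$, so its first two $s$-derivatives are $O(n)$ on $|s|\le2t_0$. With $\sigma=\iota t\tr(T_n\Delta)/p=O(1/n)$,
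\[
\phi(H+t\Delta)-\phi(H)=\Psi(t,s_H+\sigma)-\Psi(0,s_H).
\]
The preceding bounds prove \eqref{eq:sa}, also for complex $(t,H)$. At $H=0$ we have $\partial_s\Psi(0,0)=-\sqrt{n/k}\,\tr D$, and the same bounds give
\begin{align*}
\phi(t\Delta)&=\Psi(t,0)-\Psi(0,0)+\sigma\,\partial_s\Psi(0,0)+O_{L^2}(1/n)\\
&=\sqrt{n/k}\sum_{m\ge1}t^m\tau_m^*(\Delta,\dots,\Delta)+O_{L^2}(1/n),
\end{align*}
uniformly in $|t|\le t_0$.

The function $\int\phi(H+t\Delta)\,d\mu_j$ is holomorphic. It is bounded because $\mu_j$ has mass zero, and it is divisible by $t^j$ because $\mu_j$ annihilates lower degrees. By \eqref{eq:norm}, \eqref{eq:mom} and Cauchy's estimate, its $t^j$ coefficient at $H=0$ is $v_{n,j}+O(1/n)$. This proves \eqref{eq:sb}.

\emph{The determinant.} Let $Y=U'S\widetilde U$. Each entry is $w'S\widetilde w$ for independent columns $w$ and $\widetilde w$. Condition on the matrices $A_l$ and on the column with the smaller $r_l$. Then \eqref{eq:subg} shows that the real and imaginary parts of the entry are sub-Gaussian with variance proxy $C/n$. There are at most $4K^2$ entries, so $\E\exp(c_1n\|Y\|^2)\le C$ for some $c_1>0$.

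The matrix $\Theta=JY\widetilde JY'$ has bounded size and $\|\Theta\|\le\|Y\|^2\le C$. It satisfies $\tr\Theta^m=\tr(S\Delta S\widetilde\Delta)^m$, and therefore
\[
\det(I-tS\Delta S\widetilde\Delta)^{-n/2}=\exp\Bigl(\frac n2\sum_{m\ge1}\frac{t^m}m\tr\Theta^m\Bigr).
\]
The modulus is at most $\exp(C|t|n\|Y\|^2)$. Its integral against $\mu_i\otimes\mu_j$ is thus holomorphic and bounded if $t_0$ is small. The $t^m$ coefficient of the integrand is a homogeneous polynomial of degree $m$ in $\widetilde\Delta$, so the integral is divisible by $t^j$. At $t=\epsilon^2$ this settles the case $i<j$.

For $i=j$ and $H=0$, the $t^j$ coefficient of the integrand is
\[
\frac1{j!}\Bigl(\frac n2\langle\Delta,\widetilde\Delta\rangle\Bigr)^j+O\bigl\{n^{-1}(n\|Y\|^2)^j\bigr\}.
\]
Its integral is $v_{n,j}+O(1/n)$ by \eqref{eq:norm} and \eqref{eq:mom}. This proves \eqref{eq:sc}.
\end{proof}

\paragraph{Many steps.}
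Define $\nu^\pm$ by drawing from $\nu_j^\pm$ with probability $\epsilon^{K-j}/K$ for $j=1,\dots,K$, and setting $U=0$ and $\Delta=0$ otherwise. Then
\begin{equation}\label{eq:mix}
\nu^+-\nu^-=\frac2K\sum_{j=1}^K\epsilon^{K-j}\mu_j.
\end{equation}
Let $\Delta_i^\pm\sim\nu^\pm$, $i=1,\dots,N$, all be independent.

\begin{lemma}\label{l:conf}
There is a constant $C_*$ with the following property. If $N\le\sqrt{nk}$, then on an event $\mathcal E$ of probability at least $1-Ce^{-\sqrt{nk}}$, every subset of these $2N$ matrices has a sum of norm at most $C_*$.
\end{lemma}

\begin{proof}
Since $\pm\Delta\preceq UU'$, it suffices to bound the sum of all the matrices $UU'$. Pad each $U$ with zeros to $2K$ columns and fix a column index. This gives independent vectors $w_1,\dots,w_{2N}$ with $\|w_i\|^2\le C_1$ and $\E e^{x'w_i}\le\exp(C_1\|x\|^2/\sqrt{nk})$.

For a unit vector $q\in\mathbb R^{2N}$ put $s_i=\sum_{l\le i}q_lw_l$. Then
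\[
\|s_i\|^2\le C_1+2\sum_{l\le i}q_lw_l's_{l-1}.
\]
Fix $x\ge2C_1$, and stop the martingale on the right when $\|s_i\|^2$ first exceeds $x$. Its final value $\mathcal M$ satisfies $\E e^{\lambda\mathcal M}\le\exp(4C_1\lambda^2x/\sqrt{nk})$. Therefore
\[
\mathbb P(\|s_{2N}\|^2>x)\le\mathbb P(\mathcal M>x/2)\le\exp\{-x\sqrt{nk}/(64C_1)\}.
\]
Take a union bound over a $1/2$-net of at most $5^{2N}$ vectors $q$. For a large constant $x$, this gives $\|\sum_iw_iw_i'\|\le4x$ outside an event of probability $e^{-\sqrt{nk}}$. Summing over the column indices finishes the proof.
\end{proof}

\paragraph{Completion of the proof.}
Replacing $L_n$ by $\min(L_n,n^5)$ preserves the hypotheses and cannot increase the risk, so assume $L_n\le n^5$. The hypotheses allow us to choose integers $N$ and numbers $\epsilon$, depending on $n$, such that
\[
N\le\sqrt{nk},\qquad N^2=o(\sqrt{L_n}),\qquad\epsilon=o(\delta_n),\qquad N\epsilon^K\to\infty.
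\]
Let an estimator $\widetilde\psi$ have maximal truncated risk $\varrho^2$. Since $V_{n,K}$ is bounded, we may assume $\varrho\le C$. Let $\widetilde\phi$ be $\sqrt{n/k}\{\widetilde\psi-\psi(T_n)\}$ clipped to $[-\sqrt{L_n}/2,\sqrt{L_n}/2]$.

Let $C_2$ be the sum of $C_*$ and the uniform bound on $\|\Delta\|$. For $\|H\|\le C_2\epsilon$, the law $P_H$ lies in the neighborhood, and we define
\[
b(H)=\E_H\widetilde\phi-\phi(H),\qquad r(H)=\bigl[\E_H\{\widetilde\phi-\phi(H)\}^2\bigr]^{1/2}.
\]
Set $b=r=0$ for other $H$. Then $|b|\le r\le n^3$ everywhere. If $|\phi(H)|\le\sqrt{L_n}/2$, clipping gives $r(H)\le\varrho$. Otherwise $r(H)\le2|\phi(H)|\le4\phi(H)^2/\sqrt{L_n}$.

Now let $H$ be $\epsilon$ times the sum of any fixed collection of at most $N$ steps. Adding the steps one at a time and using \eqref{eq:sa} with Minkowski's inequality gives $\E\{\phi(H)^2\mathbf 1_{\mathcal E}\}\le CN^2$. Consequently
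\begin{equation}\label{eq:rbar}
\E\,r(H)\le\bar\varrho:=\varrho+CN^2/\sqrt{L_n}+Cn^3e^{-\sqrt{nk}}=\varrho+o(1).
\end{equation}

Fix $H$ with $\|H\|\le C_*\epsilon$, and put
\[
\ell_H=\int\frac{dP_{H+\epsilon\Delta}}{dP_H}\,d(\nu^+-\nu^-).
\]
Then $\E_H\ell_H=0$. A Gaussian integral shows that the inner product in $L^2(P_H)$ of the likelihood ratios for $\Delta$ and $\widetilde\Delta$ is the integrand of \eqref{eq:sc}. With $h_n=2\epsilon^K/K$, Lemma~\ref{l:step} and \eqref{eq:mix} give, uniformly in such $H$,
\[
\int\phi(H+\epsilon\Delta)\,d(\nu^+-\nu^-)=h_n\{V_{n,K}+o(1)\},\qquad
\E_H\ell_H^2=h_n^2\{V_{n,K}+o(1)\}.
\]
The corresponding change in the mean of $\widetilde\phi$ is $\E_H[\{\widetilde\phi-\phi(H)\}\ell_H]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:one}
-\int b(H+\epsilon\Delta)\,d(\nu^+-\nu^-)\ge h_n\Bigl\{V_{n,K}-o(1)-r(H)\sqrt{V_{n,K}+o(1)}\Bigr\}.
\end{equation}

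Finally put $H_i=\epsilon(\sum_{l<i}\Delta_l^++\sum_{l>i}\Delta_l^-)$, which is independent of $\Delta_i^\pm$. Since $H_i+\epsilon\Delta_i^+=H_{i+1}+\epsilon\Delta_{i+1}^-$, the following sum telescopes, and \eqref{eq:rbar} gives
\[
\sum_{i=1}^N\E\bigl\{b(H_i+\epsilon\Delta_i^-)-b(H_i+\epsilon\Delta_i^+)\bigr\}\le2\bar\varrho.
\]
Apply \eqref{eq:one} conditionally on $H_i$, and then \eqref{eq:rbar}. The event $\|H_i\|>C_*\epsilon$ contributes $O(n^3e^{-\sqrt{nk}})=o(h_n)$ to each term. We obtain
\[
V_{n,K}-o(1)-\bar\varrho\sqrt{V_{n,K}+o(1)}\le\frac{2\bar\varrho}{Nh_n}=o(1).
\]
Hence $\varrho^2\ge V_{n,K}-o(1)$, uniformly over estimators. Only Gaussian laws were used. \qed

\subsection{Proofs of Theorems \ref{th:stair} and \ref{th:eff}}

Throughout this subsection $\|T-T_n\|\le\delta_n\to0$, and all estimates are uniform in $T$. Expansions of the next kind are known for spatial signs \citep{lwyz}; we include the short proof.

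\begin{lemma}\label{l:sign}
In Model E, $\Sigma$ commutes with $T$, and in operator norm
\[
\Sigma=T-\frac2p\Bigl\{T^2-\frac{\tr(T^2)}pT\Bigr\}+O(p^{-3/2}).
\]
For $X\in\mathbb S$ and $X_0=X-p^{-1}\tr(XT)I$,
\[
\Var(y_1'Xy_1)\le(2+Cp^{-1/2})\|T^{1/2}X_0T^{1/2}\|_F^2.
\]
\end{lemma}

\begin{proof}
The vector $y_1$ has the law of $T^{1/2}g/\sqrt w$, where $g\sim\mathcal N(0,I)$ and $w=g'Tg/p$. In every fixed $L^m$ we have $w-1=O(p^{-1/2})$. We also have $1/w=O(1)$ there, because $w\ge\|g\|^2/(Cp)$.

Work in an eigenbasis of $T$, with eigenvalues $t_a$. By sign symmetry $\Sigma$ is diagonal, with entries $t_a\E(g_a^2/w)$. Insert $1/w=1-(w-1)+(w-1)^2-(w-1)^3/w$ and use
\[
\E g_a^2(w-1)=2t_a/p,\qquad\E g_a^2(w-1)^2=2\tr(T^2)/p^2+O(p^{-2}).
\]
This proves the expansion.

Next, $y_1'Xy_1=\tr(XT)+q/w$, where $q=g'T^{1/2}X_0T^{1/2}g$. This Gaussian quadratic form has mean zero, variance $2\|T^{1/2}X_0T^{1/2}\|_F^2$ and $\|q\|_{L^4}\le3\|q\|_{L^2}$. H\"older's inequality gives $\|q/w\|_{L^2}\le(1+Cp^{-1/2})\|q\|_{L^2}$.
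\end{proof}

In Model N, $\Sigma=T$ and $\Var(y_1'Xy_1)=2\|T^{1/2}XT^{1/2}\|_F^2$. Thus in both models $\|\Sigma-T_n\|\le\delta_n+C/p$, and the matrices $Z_i=T_n^{-1/2}(y_iy_i'-\Sigma)T_n^{-1/2}$ satisfy
\begin{equation}\label{eq:cov}
\Var\langle X,Z_i\rangle\le2\|X-\iota p^{-1}\tr(X)T_n\|_F^2+o(1)\|X\|_F^2.
\end{equation}
We write $[\cdot]_Z$ for the seminorm defined by their law. Taylor's formula on the eigenvalues also gives
\begin{equation}\label{eq:bias}
\begin{gathered}
\psi(T)=\psi(\Sigma)+\chi(\Sigma)+O(kp^{-3/2}),\\
\chi(\Sigma)=\frac{2\iota}p\tr\Bigl[f'(\Sigma)\Bigl\{\Sigma^2-\frac{\tr(\Sigma^2)}p\Sigma\Bigr\}B_n\Bigr].
\end{gathered}
\end{equation}
The remainder is $o(\sqrt{k/n})$.

\begin{lemma}\label{l:var}
(i) For fixed $j$, we have $[\tau_j]_Z^2\le v_{n,j}+o(1)$, and every trace form of degree $j$ satisfies
\[
[h]_Z\le C\max(\|A_1\|,\|A_1\|_1/k)\prod_{l\ge2}\|A_l\|.
\]

(ii) Fix $C_0$ and $\gamma_0\in[1/2,1)$. There are constants $C$ and $\rho<1$ such that $[h]_Z\le C\rho^j$ for every trace form of degree $j\le C_0\log n$ with $\max_l\|A_l\|\le C_0$, $\|A_1\|_1\le C_0k$ and $\|A_l\|_F^2\le\gamma_0n$ for $l\ge2$.
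\end{lemma}

\begin{proof}
By \eqref{eq:cov}, $\operatorname{Cov}(Z)\preceq C\operatorname{Cov}(W)$. The displayed bound in (i) then follows from Lemma~\ref{l:wick}, and it covers $j=1$ in (ii). The claim on $\tau_1$ is \eqref{eq:cov} with $X=D$, since $\|D\|_F^2\le Ck$.

Let $j\ge2$ and fix $\eta>0$. By \eqref{eq:cov}, $\operatorname{Cov}(Z)$ is dominated by the covariance of $(1+\eta)\widetilde W$, where
\[
\widetilde W=W+C_\eta n^{-1/2}\xi I
\]
and $\xi$ is an independent standard normal variable. Expand a form $h$ according to the set $\mathcal J$ of positions that receive the multiple of $I$. Let $h_{\mathcal J}$ be the form with $I$ in those positions, and let $s=|\mathcal J|$. In the second moment of the symmetrized piece, only permutations that preserve $\mathcal J$ contribute. Minkowski's inequality therefore gives
\begin{equation}\label{eq:J}
\frac{[h]_Z}{(1+\eta)^j}\le\sum_{\mathcal J:\,s<j}\sqrt{s!}\Bigl(\frac{C_\eta}n\Bigr)^s[h_{\mathcal J}]_W
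+\sqrt{\frac{j!\,n}k}\Bigl(\frac{C_\eta}n\Bigr)^j|h(I,\dots,I)|.
\end{equation}
For the forms considered here, $|h(I,\dots,I)|\le kC^j$. The last term is thus at most $Cn(C\sqrt j/n)^j$.

For $h=\tau_j$ with $j$ fixed, Lemma~\ref{l:wick} shows that the right side of \eqref{eq:J} is $[\tau_j]_W+O(1/n)$. Letting $n\to\infty$ and then $\eta\to0$ completes (i).

In (ii), $h_{\mathcal J}$ is a trace form obtained by multiplying neighboring matrices. At most $2s+1$ of the original matrices, counting $A_1$, are affected. Apply Lemma~\ref{l:wick} with $\omega_l=\sqrt{\gamma_0}$ for the unaffected matrices and $\omega_l=C^q$ for a product of $q$ affected ones. This gives $[h_{\mathcal J}]_W\le C^{s+1}\sqrt j\,\gamma_0^{j/2}$, with $C$ independent of $j$. The right side of \eqref{eq:J} is then at most
\[
C\sqrt j\,\gamma_0^{j/2}(1+C\sqrt j/n)^j+Cn(C\sqrt j/n)^j\le C'\sqrt j\,\gamma_0^{j/2}.
\]
It remains to choose $\eta$ and $\rho$ with $(1+\eta)\sqrt{\gamma_0}<\rho<1$.
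\end{proof}

Let $P$ be a polynomial on $\mathbb S$ of degree $m=O(\log n)$. Form $\widehat P$ by writing each homogeneous part as a multilinear form and averaging it over distinct matrices $y_iy_i'$. Suppose that
\[
P(\Sigma+T_n^{1/2}XT_n^{1/2})=P(\Sigma)+\sum_{j=1}^mh_j(X,\dots,X)
\]
with $j$-linear forms $h_j$. Substituting $y_iy_i'=\Sigma+T_n^{1/2}Z_iT_n^{1/2}$ gives the Hoeffding decomposition
\[
\widehat P=P(\Sigma)+\sum_{j=1}^m\binom nj^{-1}\sum_{i_1<\dots<i_j}h_j^s(Z_{i_1},\dots,Z_{i_j}).
\]
Terms with different index sets are orthogonal. Hence
\begin{equation}\label{eq:hoef}
\frac nk\Var\widehat P=\sum_{j=1}^m\frac{n^j}{(n)_j}[h_j]_Z^2=\{1+o(1)\}\sum_{j=1}^m[h_j]_Z^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:stair}]
The lower bound is Theorem~\ref{th:lower}. For the upper bound, let $P$ be the Taylor polynomial of $\psi$ of degree $K$ at $T_n$, and use the estimator $\widehat P+\chi(T_n)$. By \eqref{eq:tau} and \eqref{eq:bias}, its bias is at most
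\[
Ck(\delta_n+1/p)^{K+1}+C(k/p)(\delta_n+1/p)+Ckp^{-3/2}=o(\sqrt{k/n}).
\]
The difference $h_j-\tau_j$ is a finite sum of forms $\tau_l$, $j<l\le K$, in which $l-j$ arguments equal $T_n^{-1/2}(\Sigma-T_n)T_n^{-1/2}$. This matrix has norm $o(1)$, so $[h_j-\tau_j]_Z=o(1)$ by Lemma~\ref{l:var}(i). The same lemma and \eqref{eq:hoef} bound the normalized variance by $V_{n,K}+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eff}]
We have $G_n(f)=\widehat P$ for $P(\Sigma)=\tr\{f_n(\Sigma)B_n\}$, and $|P(\Sigma)-\psi(\Sigma)|\le kn^{-2}$. The form $h_j$ is given by \eqref{eq:AM} and \eqref{eq:tau}, with $f_n$ in place of $f$ and $(zI-\Sigma)^{-1}$ in place of $R(z)$. This changes $A(z)$ and $M(z)$ by $o(1)$ in operator norm, and $M(z)$ by $o(k)$ in trace norm.

Assumption~\ref{a4} and Lemma~\ref{l:var}(ii) now give $[h_j]_Z\le C\rho^j$ for all $j\le m$. Lemma~\ref{l:var}(i) gives $[h_j]_Z^2\le v_{n,j}+o(1)$ for each fixed $j$. By \eqref{eq:hoef},
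\[
\frac nk\E\{G_n(f)-\psi(\Sigma)\}^2\le V_n+o(1).
\]

The same argument shows that $G_n(z^2f')$ and $G_n(zf')$ estimate the corresponding functionals of $\Sigma$, which are $O(k)$, with $L^2$ error $O(\sqrt{k/n})$. By \eqref{eq:hoef} and Lemma~\ref{l:var}(i) with $B_n=I$, the statistic $\widehat m$ estimates $\tr(\Sigma^2)/p$ with $L^2$ error $O(1/p)$. Its truncation only reduces this error. Since $0\le\widehat m\le\sqrt p$, the second term in \eqref{eq:dss} differs from $\chi(\Sigma)$ in $L^2$ by at most
\[
Cp^{-1}\bigl(\sqrt p\,\sqrt{k/n}+k/p\bigr)=o(\sqrt{k/n}).
\]
Together with \eqref{eq:bias}, this proves the upper bound.

If $\log(1/\delta_n)=o(\log n)$, Theorem~\ref{th:lower} applies for every fixed $K$. Since $V_{n,K}\to V_n$ as $K\to\infty$, uniformly in large $n$, the matching lower bound follows.
\end{proof}

\subsection{Proofs of Propositions \ref{pr:pc} and \ref{pr:sep}}

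Here $\beta=O(1/n)$ and $D_\iota=D$, so \eqref{eq:v} also holds for $j=1$. Let $\varpi$ be the spectral measure of $T_n$ at the vector $\theta$. Then
\begin{equation}\label{eq:ag}
\alpha=\Bigl\{\int\frac{x\,d\varpi(x)}{(z-x)(w-x)}\Bigr\}^2,\qquad
\gamma=c_n\int\frac{\lambda^2\,dF_n(\lambda)}{(z-\lambda)(w-\lambda)}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:pc}]
Put $\lambda=1+d$, take $x_*\in(1,\lambda)$, and let $\mathcal S$ consist of two short intervals around $1$ and $\lambda$. Uniformly on $\Gamma\times\Gamma$,
\[
\alpha\to\Bigl\{\frac{\lambda t}{(z-\lambda)(w-\lambda)}+\frac{1-t}{(z-1)(w-1)}\Bigr\}^2,\qquad
\gamma\to\frac c{(z-1)(w-1)}.
\]
Taking residues at $z=w=\lambda$ gives
\[
v_{n,j}\to\frac2{d^2}\Bigl(\frac c{d^2}\Bigr)^{j-1}\bigl\{2\lambda t(1-t)+(j-1)^2\lambda^2t^2\bigr\}.
\]
If $d\le\sqrt c$, these limits have an infinite sum, and (ii) follows from Theorem~\ref{th:lower} because $K$ is arbitrary. If $d>\sqrt c$, choose $x_*>1+\sqrt c$. Assumption~\ref{a4} then holds, and (i) follows from Theorem~\ref{th:eff} and $\sum_{m\ge0}m^2\rho^m=\rho(1+\rho)/(1-\rho)^3$.
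\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sep}]
On the inner sides of the rectangles, $|z-\lambda|\ge|\operatorname{Re}z-\lambda|$ and $\operatorname{Re}z$ is close to $x_*$. The other sides are far from $\mathcal S$. Hence $\Xi(x_*)<1$ implies Assumption~\ref{a4}, which proves (i).

For (ii), let $\mathcal I(t_0,\dots,t_j)=(2\pi\ii)^{-1}\oint_\Gamma f(z)\prod_{l=0}^j(z-t_l)^{-1}dz$. By \eqref{eq:v} and \eqref{eq:ag},
\[
v_{n,j}=2c^{j-1}\int\mathcal I^2\;t_0t_j\,d\varpi(t_0)\,d\varpi(t_j)\prod_{l=1}^{j-1}t_l^2\,dF(t_l)+o(1).
\]
We replaced $F_n$ by $F$ using the continuity of $\mathcal I$ on the compact set $\mathcal S^{j+1}$. Deform the contour to the line $\operatorname{Re}z=x_*$. Fourier inversion then gives
\[
|\mathcal I|=q(0)\prod_{l=0}^j|x_*-t_l|^{-1},
\]
where $q$ is the continuous density of $\sum_{l=0}^jE_l/(x_*-t_l)$ and the $E_l$ are independent standard exponential variables.

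Now draw $t_1,\dots,t_{j-1}$ independently from the probability measure proportional to $\lambda^2(x_*-\lambda)^{-2}dF(\lambda)$. By Jensen's inequality, for some $c_1>0$ independent of $j$,
\[
\liminf_{n\to\infty}v_{n,j}\ge c_1\,\Xi(x_*)^{j-1}\inf_{t_0,t_j\in\mathcal S}\{\E\,q(0)\}^2.
\]
The variables $E_l/(x_*-t_l)$, $1\le l<j$, are independent and identically distributed, with finite variance and a bounded density. Their mean is zero because $\Xi'(x_*)=0$. Under these conditions, the density of the standardized sum converges uniformly to the normal density \citep[Chapter VII]{petrov}. The density of the sum itself is therefore at least $c_2/\sqrt j$ on $[-\sqrt j,\sqrt j]$ for large $j$.

The sum of the two remaining terms lies in this interval with probability at least $1/2$ for large $j$, uniformly in $t_0$ and $t_j$. Thus $\E\,q(0)\ge c_2/(2\sqrt j)$, and
\[
\liminf_{n\to\infty}v_{n,j}\ge c_3\,\Xi(x_*)^{j-1}/j
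\]
for large $j$. The sum over $j$ diverges when $\Xi(x_*)\ge1$, and Theorem~\ref{th:lower} gives (ii).
\end{proof}

\end{document}
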